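\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathfrak K}
\newcommand{\p}{\partial}
\newcommand{\HSC}{\mathrm{HSC}}
\newcommand{\HBSC}{\mathrm{HBSC}}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}{\overline}

\title[A converse to the Ahlfors--Schwarz lemma]{A converse to the Ahlfors--Schwarz lemma on complete Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ahlfors--Schwarz lemma turns an upper curvature bound into a lower bound for the Kobayashi--Royden metric. We prove a sharp converse: on a complete Hermitian manifold whose Chern bisectional curvature is at least $-\lambda$, the square of the Kobayashi--Royden metric is at most $\lambda/2$ times the given metric. Nothing is assumed about the torsion, and no upper curvature bound is needed. This gives a Schwarz lemma for maps from such manifolds to arbitrary complex manifolds. It also gives the optimal, dimension-free constants in a conjecture of Greene and Wu. The proof constructs holomorphic discs from an $L^2$ extension theorem and Brouwer's fixed point theorem.
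\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected complex manifold and let $\D\subset\C$ be the unit disc. The Kobayashi--Royden pseudometric of $M$ is
\[
\K_M(v)=\inf\{1/r:\ r>0,\ u:\D\to M \text{ holomorphic},\ u'(0)=rv\},\qquad v\in T^{1,0}M.
\]
It does not increase under holomorphic maps. Ahlfors' form of the Schwarz lemma (\cite{Ahl38}, \cite{Kob98}) bounds it from below. If a Hermitian metric $h$ on $M$ has holomorphic sectional curvature $\HSC(M,h)\le-\kappa<0$, then
\begin{equation}\label{ahlfors}
\K_M(v)^2\ge\frac{\kappa}{2}|v|_h^2 .
\end{equation}
Here and below, curvature means the curvature of the Chern connection, normalized so that $(1-|z|^2)^{-2}|dz|^2$ has $\HSC=-2$. For the holomorphic bisectional curvature, $\HBSC(M,g)\ge-\lambda$ means that $R^g(w,\bar w,v,\bar v)\ge-\lambda|w|_g^2|v|_g^2$ for all $v,w$.

Yau \cite{Yau78} discovered that the disc in Ahlfors' lemma can be replaced by a complete K\"ahler manifold whose curvature is bounded from below. Chen--Cheng--Lu \cite{CCL79} and Royden \cite{Roy80} refined his theorem. These results compare two metrics by a maximum principle, so the target must carry a negatively curved metric. For a noncompact Hermitian domain there is a second restriction. The Levi form of the distance function involves the torsion, and the extensions of Chen--Yang \cite{CY84} and Tosatti \cite{Tos07} assume that the torsion is bounded; see also \cite{Yu22}. On compact manifolds no such hypothesis is needed, and Xiong--Yang--Yau \cite{XYY24} obtained Schwarz lemmas and comparison theorems there for Hermitian manifolds and for abstract vector bundles.

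Both restrictions would disappear if a lower curvature bound produced \emph{large holomorphic discs}, that is, if \eqref{ahlfors} had a converse. Greene and Wu \cite[p.~112]{GW79} conjectured such a converse for simply connected complete K\"ahler manifolds of negatively pinched sectional curvature, with a constant depending only on the curvature bounds. Wu and Yau proved the following by constructing holomorphic charts of uniform size.

\begin{thm}[Wu--Yau \cite{WY20}]\label{WY}
Let $(M,g)$ be a complete K\"ahler manifold with $-b\le \HSC(M,g)\le-a<0$. There is a constant $C$, depending on $a$, $b$ and $\dim M$, such that $C^{-1}|v|_g\le\K_M(v)\le C|v|_g$.
\end{thm}

Our main result is a converse to \eqref{ahlfors} with the same constant. It needs neither the K\"ahler condition nor an upper curvature bound.

\begin{thm}\label{main}
Let $(M,g)$ be a complete Hermitian manifold with $\HBSC(M,g)\ge-\lambda$, where $\lambda\ge0$. Then
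\begin{equation}\label{maineq}
\K_M(v)^2\le\frac{\lambda}{2}|v|_g^2\qquad\text{for all } v\in T^{1,0}M.
\end{equation}
\end{thm}

\noindent Equality holds on complex hyperbolic space of holomorphic sectional curvature $-\lambda$, so the constant is optimal in every dimension. The first application is a Schwarz lemma with no condition on the torsion of the domain and no curvature condition on the target.

\begin{cor}\label{schwarz}
Let $(M,g)$ be as in Theorem \ref{main}, and let $f:M\to N$ be a holomorphic map to a complex manifold. Then
\[
\K_N(f_*v)^2\le\frac\lambda2|v|_g^2 .
\]
In particular, if $h$ is a Hermitian metric on $N$ with $\HSC(N,h)\le-\kappa<0$, then
\[
f^*\omega_h\le\frac\lambda\kappa\,\omega_g .
\]
\end{cor}

\noindent The case $\lambda=0$ is a Liouville theorem.

\begin{cor}\label{liouville}
If $M$ carries a complete Hermitian metric with $\HBSC\ge0$, then $\K_M\equiv0$. Every holomorphic map from $M$ to a Kobayashi hyperbolic manifold is constant.
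\end{cor}

\noindent We also obtain the optimal form of Theorem \ref{WY}. The constants do not depend on the dimension, as Greene and Wu predicted.

\begin{thm}\label{GW}
Let $(M,g)$ be a complete K\"ahler manifold with $-b\le\HSC(M,g)\le-a\le0$. Then
\begin{equation}\label{GWeq}
\frac a2|v|_g^2\le\K_M(v)^2\le\frac b2|v|_g^2 .
\end{equation}
The same holds for a complete Hermitian metric with $\HBSC\ge-b$ and $\HSC\le-a\le0$.
\end{thm}

\noindent Both bounds are attained on the polydisc $\D^n$, where $a=b/n$.

\subsection{Holomorphic discs and abstract vector bundles}

Theorem \ref{main} is a case of a local statement about vector bundles. We give a real tangent vector $v+\bar v$ the length $|v|_g$, and write $B(p,r)$ for metric balls.

Let $(E,H)$ be a Hermitian holomorphic vector bundle over $(M,g)$, and let $\phi:E\to T^{1,0}M$ be a holomorphic bundle map. We consider the conditions
\begin{equation}\label{hyp}
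|\phi(\xi)|_g\le|\xi|_H,\qquad R^E(w,\bar w,\xi,\bar\xi)\ge-\lambda|w|_g^2|\xi|_H^2
\end{equation}
for $\xi\in E_x$ and $w\in\phi(E_x)$, where $\lambda\ge0$. The curvature is tested only in the directions of the image of $\phi$. This image need not be integrable or of constant rank.

\begin{thm}\label{bundle}
For each $\theta\in(0,1)$ there is a constant $L$, depending only on $\theta$, with the following property. Let $p\in M$ and $0\ne e\in E_p$ satisfy $\lambda|e|_H^2\le2\theta$. Suppose that the closed ball of radius $L|e|_H$ about $p$ is compact and that \eqref{hyp} holds on it. Then there are a holomorphic map $u:\D\to B(p,L|e|_H)$ and a holomorphic section $s$ of $u^*E$ such that
\[
u(0)=p,\qquad s(0)=e,\qquad u'=\phi(s).
\]
\end{thm}

\noindent Taking $E$ to be a subbundle of $T^{1,0}M$ gives \eqref{maineq} for the Kobayashi--Royden metric of a holomorphic distribution. Taking $E=T^{1,0}M$ gives a local estimate with an absolute constant.

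\begin{cor}\label{local}
There is an absolute constant $L_0$ such that the following holds. If a closed ball of radius $r$ about $p$ in a Hermitian manifold is compact, and $\HBSC\ge-\lambda$ on it for some $\lambda\ge0$, then
\[
\K_{B(p,r)}(v)\le\max\{\sqrt\lambda,\,L_0/r\}\,|v|_g\qquad\text{for all }v\in T^{1,0}_pM.
\]
\end{cor}

\subsection{The method and related work}

A lower curvature bound allows one to extend $e$ to a holomorphic section of controlled norm along any \emph{given} disc. This is the Ohsawa--Takegoshi theorem \cite{OT87}, in the optimal form due to B\l ocki \cite{Blo13} and Guan--Zhou \cite{GZ15}. We use Brouwer's theorem to find a disc whose own derivative is such an extension. The norm is chosen so that the discs in question form a compact family and so that nothing is lost in the constant.

To confine the discs we make a ball complete by a conformal change, a device familiar from Ricci flow \cite{Hoc16}. This change destroys the lower curvature bound. We restore it on each disc by passing to a superharmonic majorant of the logarithm of the conformal factor. That step uses only the gradient of a cut-off function, which is why the torsion never appears.

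Discs and curvature have recently been related by a different, variational method. It underlies OpenAI's proof of Kobayashi's ampleness conjecture for compact K\"ahler manifolds \cite{OAI26}; see \cite{Zha26}, \cite{QT26} and \cite{LSWZ26} for its history and for extensions, including non-K\"ahler ones. The closest statement known to us is Zhang's volume Schwarz lemma \cite{Zha26}. On a compact K\"ahler manifold with Ricci curvature bounded below, it bounds the volume form from below in terms of the Kobayashi indicatrix, and so yields a large disc in some direction. Theorem \ref{main} assumes more about the curvature, but it prescribes the direction and applies to all complete Hermitian metrics. As in \cite{Zha26}, we use a mean value inequality for boundary continuity and Forstneri\v c's Stein neighborhoods \cite{For07}.

\begin{remark}
Our proof needs the bisectional curvature. It does not give \eqref{maineq} under a lower bound on the Ricci or holomorphic sectional curvature alone. Thus Corollary \ref{schwarz} does not contain the Schwarz lemmas cited above that assume only such bounds.
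\end{remark}

\section{Extension of sections over the disc}

In this section we prove the two linear results that are needed for Theorem \ref{bundle}. On $\D$ we write $t=|z|^2$ and $\Delta=\p_z\p_{\bar z}$. We denote by $dA$ the Lebesgue measure divided by $\pi$, so that $\int_\D f(t)\,dA=\int_0^1f(t)\,dt$.

The first lemma is a one-variable version of the optimal extension theorem of Guan--Zhou \cite{GZ15}. We include a proof, whose multipliers come from their argument.

\begin{lemma}\label{extension}
Let $c>0$ be a smooth function on $(0,1)$ with $m=\int_0^1c\,dt<\infty$. Suppose that $tc(t)$ is increasing and that $1/(tc)$ is integrable near $0$. Let $F\to\D$ be a holomorphic vector bundle with a smooth Hermitian metric of semipositive curvature. Let $\Psi$ be superharmonic on $\D$ with $\Psi(0)<\infty$. Then for each $e\in F_0$ there is a holomorphic section $\sigma$ of $F$ with $\sigma(0)=e$ and
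\[
\int_\D|\sigma|^2\exp(\Psi)\,c\,dA\le m\,|e|^2\exp\Psi(0).
\]
\end{lemma}

\begin{proof}
We claim that every smooth compactly supported section $\zeta$ of $F^*$ satisfies
\begin{equation}\label{dual}
|\zeta(0)|^2\exp(-\Psi(0))\le m\int_\D|\p_{\bar z}\zeta|^2\,\frac{\exp(-\Psi)}{tc}\,dA .
\end{equation}
Radial mollifications of $\Psi$ are smooth and superharmonic, and they increase to $\Psi$. By dominated convergence we may assume that $\Psi$ is smooth near a closed disc, centered at $0$, containing the support of $\zeta$. Absorbing $\Psi$ into the metric, we may assume $\Psi=0$.

Write $z=\exp(-w)$ and $x=w+\bar w=-\log t\in(0,\infty)$. Let $N,U,V,a,b$ be the functions of $x$ obtained by averaging
\[
|\zeta|^2,\quad|\nabla_{\bar w}\zeta|^2,\quad|\nabla_w\zeta|^2,\quad
\operatorname{Re}\langle\nabla_{\bar w}\zeta,\zeta\rangle,\quad
\operatorname{Re}\langle\nabla_w\zeta,\zeta\rangle
\]
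over circles. The curvature of $F^*$ is seminegative, so
\[
\p_{\bar w}\langle\nabla_w\zeta,\zeta\rangle-\p_w\langle\nabla_{\bar w}\zeta,\zeta\rangle
=|\nabla_w\zeta|^2-|\nabla_{\bar w}\zeta|^2-R^{F^*}(\p_w,\p_{\bar w},\zeta,\bar\zeta)
\ge|\nabla_w\zeta|^2-|\nabla_{\bar w}\zeta|^2 .
\]
Therefore
\[
N'=a+b,\qquad(b-a)'\ge V-U,\qquad a^2\le UN,\qquad b^2\le VN .
\]
Put $y(x)=tc(t)$, $Y(x)=\int_0^xy$ and $P(x)=Y(x)^{-2}\int_0^xY$. Then $Y(\infty)=m$ and $P'=(1-2yP)/Y$. Since $y$ decreases in $x$, we have $y(x)\int_0^xY\le\int_0^xyY=Y(x)^2/2$, that is, $yP\le1/2$. Hence
\begin{align*}
\Big(\frac NY-P(b-a)\Big)'
&\le-\frac{yN}{Y^2}+(1-yP)\frac{2a}{Y}+P\,\frac{2yb}{Y}+P(U-V)\\
&\le-\frac{yN}{Y^2}+(1-yP)\Big(\frac Uy+\frac{yN}{Y^2}\Big)+P\Big(V+\frac{y^2N}{Y^2}\Big)+P(U-V)=\frac Uy .
\end{align*}
The function being differentiated vanishes for small $x$. It tends to $|\zeta(0)|^2/m$ as $x\to\infty$, because $P=O(x)$ and $a,b=O(\exp(-x/2))$. Since $\int_0^\infty(U/y)\,dx=\int_\D|\p_{\bar z}\zeta|^2(tc)^{-1}dA$, we obtain \eqref{dual}.

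By \eqref{dual} and the Hahn--Banach theorem, there is a measurable section $f$ of $F$ such that
\[
\int_\D|f|^2\exp(\Psi)\,tc\,dA\le m|e|^2\exp\Psi(0),\qquad
-\int_\D(\p_{\bar z}\zeta)(f)\,dA=\zeta(0)(e)
\]
for all $\zeta$. The section $f$ is locally integrable, by the Cauchy--Schwarz inequality. The second identity says that $f$ is holomorphic away from $0$, with at most a simple pole at $0$, of residue $e$. We take $\sigma=zf$.
\end{proof}

The next lemma allows us to insert a weight that has small energy but whose Laplacian has no sign.

\begin{lemma}\label{majorant}
There is an absolute constant $C_0$ with the following property. Let $q\in C^1(\D)\cap C(\bar\D)$ satisfy $q\ge0$, $q(0)=0$ and
\[
J=\int_\D\frac{|\nabla q|^2}{|z|}\,dA<\infty .
\]
Then there is a superharmonic function $\hat q$ on $\D$ with $\hat q\ge q$ almost everywhere and $\hat q(0)\le C_0\sqrt J$.
\end{lemma}

\begin{proof}
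Hardy's inequality on each radius gives $\int_\D q^2|z|^{-3}dA\le4J$. Extend $q$ to $\D_2=\{|z|<2\}$ by $q(z)=q(1/\bar z)$. Choose $\beta\in C_c^\infty(\frac12,2)$ with $\beta\ge0$ and $\sum_{k\ge0}\beta(2^kr)=1$ for $0<r\le1$. Put $q_k=\beta(2^k|z|)\,q$. Then $q_k\in W_0^{1,2}(\D_2)$, $\sum_kq_k=q$ on $\D$, and
\[
\|\nabla q_k\|_{L^2}^2\le C2^{-k}J .
\]
Let $v_k$ minimize the Dirichlet integral among the functions in $W^{1,2}_0(\D_2)$ that are at least $q_k$ almost everywhere. It is nonnegative and superharmonic, and $\|\nabla v_k\|_{L^2}\le\|\nabla q_k\|_{L^2}$. It is harmonic on $\{|z|<2^{-k-1}\}$, because $q_k=0$ there and the harmonic replacement of $v_k$ is an admissible competitor.

Thus $v_k(0)$ is the average of $v_k$ over the circle $|z|=2^{-k-2}$. Integrating along radii from this circle to $|z|=2$, we get
\[
v_k(0)\le C\sqrt{k+3}\,\|\nabla v_k\|_{L^2}\le C'\sqrt{k+3}\;2^{-k/2}\sqrt J .
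\]
The function $\hat q=\sum_kv_k$ has the required properties.
\end{proof}

\section{A sharp estimate for superharmonic functions}

In this section we prove the inequality that gives the optimal constant in Theorem \ref{main}. For $0<t<1$ define
\[
\Gamma(t)=\frac{1+t}{1-t}\log\frac1t-2,\qquad c_0(t)=\frac{2\Gamma(t)}{(1-t)^2}.
\]
A direct computation shows that
\begin{equation}\label{ode}
(t\Gamma')'=\frac{2\Gamma}{(1-t)^2}=c_0 .
\end{equation}
Thus $\Gamma$ is the Green function of the linearized Liouville equation on the Poincar\'e disc.

\begin{lemma}\label{weight}
The function $tc_0(t)$ is positive and increasing, and $\int_0^1c_0\,dt=1$.
\end{lemma}

\begin{proof}
With $t=\exp(-2r)$ we have $tc_0=(r\cosh r-\sinh r)/\sinh^3r>0$. Its derivative in $r$ has the sign of $3\sinh2r-2r(2+\cosh2r)$. This is negative, as one sees by comparing Taylor coefficients. Finally, $t\Gamma'$ tends to $-1$ as $t\to0$ and to $0$ as $t\to1$, so \eqref{ode} gives the value of the integral.
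\end{proof}

\begin{lemma}\label{sharp}
Let $\psi\in C^\infty(\bar\D)$ be superharmonic, with $\psi=0$ on $\p\D$. Then for every $a\in(0,1)$,
\[
\int_\D(-\Delta\psi)\exp(\psi-\psi(0))\,c_0\,dA\ \ge\ 2a\Big(1-\frac{\exp(-\psi(0))}{1-a^2}\Big).
\]
\end{lemma}

\begin{proof}
Put
\[
f=\frac{\exp(\psi-\psi(0))}{(1-at)^2},\qquad\mathcal L=-\Delta+\frac{2a}{(1-at)^2}.
\]
We have $\Delta f\ge f\Delta\log f$ and $\Delta\log f=\Delta\psi+2a(1-at)^{-2}$. Hence
\begin{equation}\label{Lf}
(-\Delta\psi)f\ge\mathcal Lf .
\end{equation}
On radial functions $\Delta=\frac d{dt}t\frac d{dt}$. The function $k(t)=(1+at)/(1-at)$ satisfies $\mathcal Lk=0$. By \eqref{ode}, so does
\[
\Gamma_a(t)=\Gamma(at)-\Gamma(a)\frac{k(t)}{k(1)}\qquad(0<t\le1).
\]
The quotient $\Gamma(at)/k(t)=-\log(at)-2(1-at)/(1+at)$ is decreasing. Therefore $0\le\Gamma_a(t)\le\Gamma(at)$ and $\Gamma_a(1)=0$. The Wronskian $t(\Gamma_a'k-\Gamma_ak')$ is constant, and it equals $-1$ as one sees by letting $t\to0$. So $\Gamma_a'(1)=-1/k(1)$.

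Let $\tilde f(t)$ be the average of $f$ over the circle $|z|^2=t$. Integration by parts gives
\begin{equation}\label{green}
\int_\D\Gamma_a\,\mathcal Lf\,dA=\Big[t\Gamma_a'\tilde f-t\Gamma_a\tilde f'\Big]_0^1
=f(0)-\frac{\tilde f(1)}{k(1)}=1-\frac{\exp(-\psi(0))}{1-a^2}.
\end{equation}
By Lemma \ref{weight}, $c_0(t)\ge a\,c_0(at)\ge2a\Gamma_a(t)(1-at)^{-2}$. Since $-\Delta\psi\ge0$, the integral in the statement is at least $2a\int_\D\Gamma_a(-\Delta\psi)f\,dA$. The lemma now follows from \eqref{Lf} and \eqref{green}.
\end{proof}

\section{Construction of holomorphic discs}

In this section we prove Theorem \ref{bundle}. After multiplying $g$ and $H$ by the same constant and increasing $\lambda$, we may assume that
\[
|e|_H=1,\qquad\lambda=2\theta .
\]

\subsection{The setup}
Put $c_1(t)=(t(1-t))^{-1/2}$. Then $\int_0^1c_1\,dt=\pi$ and $tc_1$ is increasing. Define $\delta>0$ and $c$ by
\[
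1+\pi\delta=\theta^{-1/4},\qquad c=c_0+\delta c_1 .
\]
The function $c$ satisfies the hypotheses of Lemma \ref{extension}, with $m=\theta^{-1/4}$. Set
\[
A=\frac{\theta^{-1/2}}{\delta(1-\theta^{1/2})(1-\theta^{1/4})},\qquad\varepsilon=\frac18\log\frac1\theta,
\]
and choose $L$ so that
\begin{equation}\label{L}
8C_0\sqrt A<\varepsilon L .
\end{equation}
These constants depend only on $\theta$. The constants chosen from now on may depend on the geometry of $M$.

There is a smooth function $\eta\le1$ on $M$ such that $\eta(p)=1$, $|d\eta|_g\le4/L$, and $\Omega=\{\eta>0\}$ is relatively compact in $B(p,L)$. To construct it, approximate $2-3d(p,\cdot)/L$ within $1/4$ by a smooth function with Lipschitz constant at most $4/L$. Then compose with a smooth function of slope in $[0,1]$ that is the identity on $(-\infty,\frac12]$ and equals $1$ on $[\frac32,\infty)$.

On $\Omega$ put $\tilde g=\eta^{-2}g$. This metric is complete, because $\log\eta$ is Lipschitz for it. For $|v|_g=1$ we have
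\[
\HSC(\tilde g,v)=\eta^2\,\HSC(g,v)+2\eta\,\p\bar\p\eta(v,\bar v)-2|\p\eta(v)|^2 .
\]
Since $\bar\Omega$ is compact, $\HSC(\Omega,\tilde g)\le\Lambda$ for some $\Lambda>0$.

Let $\mathcal A$ be the set of continuous maps $u:\bar\D\to\Omega$ that are holomorphic on $\D$ and satisfy $u(0)=p$. For $u\in\mathcal A$ put $\rho_u=|u'|^2_{\tilde g}$. The Bochner formula gives $\Delta\rho_u\ge-\Lambda\rho_u^2$. By the mean value inequality for such functions \cite[Lemma 4.3.2]{MS12}, there is $\hbar>0$, depending only on $\Lambda$, such that every disc $D(z,r)\Subset\D$ satisfies
\begin{equation}\label{mean}
\int_{D(z,r)}\rho_u\,dA\le\hbar\quad\Longrightarrow\quad\rho_u(z)\le\frac8{r^2}\int_{D(z,r)}\rho_u\,dA .
\end{equation}
Choose $\tau\in(0,1)$ so close to $1$ that
\begin{equation}\label{tau}
A\sqrt{1-\tau}\le\hbar/2,\qquad2\theta A\log(1/\tau)<\varepsilon .
\end{equation}
Fix $\chi\in C_c^\infty(\D)$ with $0\le\chi\le1$ and $\chi=1$ on $\{t\le\tau\}$. We write
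\[
G[\rho](z)=\int_\D\log\Big|\frac{1-\bar wz}{z-w}\Big|^2\rho(w)\,dA(w),
\]
so that $\Delta G[\rho]=-\rho$. For $u\in\mathcal A$ and a section $\sigma$ of $u^*E$ over $\D$, define
\[
\psi_u=2\theta\,G[\chi\rho_u],\qquad
\mathcal N_u(\sigma)=\int_\D\frac{|\sigma|_H^2}{\eta(u)^2}\exp(\psi_u-\psi_u(0))\,c\,dA .
\]
The function $\psi_u$ is smooth on $\bar\D$, nonnegative and superharmonic, and it vanishes on $\p\D$. If $u_j\to u$ uniformly in $\mathcal A$, then $\chi\rho_{u_j}\to\chi\rho_u$ uniformly, and hence $\psi_{u_j}\to\psi_u$ uniformly.

Finally, let
\[
\mathcal S=\big\{u\in\mathcal A:\ u'=\phi(s)\text{ for some } s\in H^0(\D,u^*E)\text{ with }\mathcal N_u(s)\le\theta^{-1/2}\big\}.
\]
This set contains the constant map $p$. Let $\mathcal K$ be its closure in $C(\bar\D,M)$, for the uniform distance $d_\infty$.

\subsection{Compactness}

\begin{prop}\label{compact}
The set $\mathcal K$ is compact and is contained in $\mathcal A$. Every $u\in\mathcal K$ satisfies
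\begin{equation}\label{Kbounds}
\int_\D\rho_u\,c_1\,dA\le A,\qquad R^E(u',\bar{u'},\xi,\bar\xi)\ge-2\theta\rho_u|\xi|_H^2\quad(\xi\in u^*E).
\end{equation}
\end{prop}

\begin{proof}
Let $u\in\mathcal S$, and write $\rho=\rho_u$ and $\psi=\psi_u$. Since $|u'|_g\le|s|_H$, we have
\begin{equation}\label{apriori0}
\int_\D\rho\exp(\psi-\psi(0))\,(c_0+\delta c_1)\,dA\le\theta^{-1/2}.
\end{equation}
As $-\Delta\psi\le2\theta\rho$, the integral in Lemma \ref{sharp} is at most $2\theta^{1/2}$. Taking $a=\theta^{1/4}$ in that lemma, we find
\[
\exp(-\psi(0))\ge(1-\theta^{1/2})(1-\theta^{1/4}).
\]
Substituting this into \eqref{apriori0} gives
\begin{equation}\label{apriori}
\int_\D\rho\exp(\psi)\,c_1\,dA\le A .
\end{equation}

We next show that the area cannot concentrate. Since $c_1\ge(1-t)^{-1/2}$, \eqref{apriori} and \eqref{tau} give $\int_{\{t>\tau\}}\rho\,dA\le\hbar/2$. Let $D(z,r)\subset\D$ with $2r<1-\tau$, and put
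\[
Z=D(z,r)\cap\{t\le\tau\},\qquad\mu=\int_Z\rho\,dA .
\]
On $Z\times Z$ the Green kernel is at least $2\log\frac{1-\tau}{2r}$. Hence $\psi\ge4\theta\mu\log\frac{1-\tau}{2r}$ on $Z$. Since $c_1\ge1$ and $\exp\psi\ge\psi$, \eqref{apriori} yields
\[
4\theta\mu^2\log\frac{1-\tau}{2r}\le A .
\]
So there is $r_0\in(0,\frac12]$, independent of $u$, such that $\int_{D(z,r)}\rho\,dA\le\hbar$ whenever $D(z,r)\subset\D$ and $r\le r_0$.

Apply \eqref{mean} with $r=r_0(1-|z|)$. On $D(z,r)$ we have $1-t\le3(1-|z|)$, so the integral of $\rho$ over this disc is at most $A\sqrt{3(1-|z|)}$. It follows that
\[
|u'(z)|_{\tilde g}\le C(1-|z|)^{-3/4},
\]
with $C$ independent of $u$. Given $z_1,z_2\in\bar\D$, join them by a path that moves radially inward by at most $|z_1-z_2|$, then across, then radially outward. Integrating along it gives
\[
d_{\tilde g}(u(z_1),u(z_2))\le C'|z_1-z_2|^{1/4}.
\]
Since $u(0)=p$ and $\tilde g$ is complete, all the images lie in one compact subset of $\Omega$. By the Arzel\`a--Ascoli theorem, $\mathcal K$ is a compact subset of $\mathcal A$.

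For $u\in\mathcal S$, the inequalities \eqref{Kbounds} follow from \eqref{apriori}, \eqref{hyp} and $\eta\le1$. They pass to uniform limits, by the locally uniform convergence of derivatives and Fatou's lemma.
\end{proof}

\subsection{Sections near a given disc}
We use the following theorem of Forstneri\v c \cite[Theorem 1.2 and Corollary 1.3]{For07}: \emph{the graph of a continuous map $\bar\D\to M$ that is holomorphic on $\D$ has a basis of open Stein neighborhoods in $\C\times M$.} We continue to write $E$ for the pullback of $E$ to $\C\times M$.

\begin{prop}\label{section}
For every $u\in\mathcal K$ there are an open neighborhood $W\subset\C\times M$ of the graph of $u$ over $\bar\D$, and a holomorphic section $S$ of $E$ over $W$, such that
\[
S(0,p)=e,\qquad\mathcal N_u\big(S(\cdot,u(\cdot))\big)<\theta^{-1/2}.
\]
\end{prop}

\begin{proof}
We first find a section along $u$ itself. Put $\Psi_1=2\theta\,G[\rho_u]$. By \eqref{Kbounds}, this function is finite and smooth on $\D$, and the metric $\exp(\Psi_1)H$ on $u^*E$ has semipositive curvature. Moreover $\Psi_1\ge\psi_u$, and by \eqref{tau},
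\begin{equation}\label{err1}
\Psi_1(0)-\psi_u(0)=2\theta\int_\D(1-\chi)\rho_u\log\frac1t\,dA\le2\theta A\log\frac1\tau<\varepsilon .
\end{equation}

Put $q=-2\log\eta(u)$. Then $q\ge0$, $q(0)=0$ and $|\nabla q|\le8\sqrt{\rho_u}/L$. Since $c_1\ge1/|z|$, \eqref{Kbounds} gives $\int_\D|\nabla q|^2|z|^{-1}dA\le64A/L^2$. By Lemma \ref{majorant} and \eqref{L}, there is a superharmonic function $\hat q$ with
\begin{equation}\label{err2}
\hat q\ge q\ \text{ almost everywhere},\qquad\hat q(0)<\varepsilon .
\end{equation}
Apply Lemma \ref{extension} to $(u^*E,\exp(\Psi_1)H)$ with $\Psi=\hat q$. We obtain a holomorphic section $\sigma$ over $\D$ with $\sigma(0)=e$. By \eqref{err1} and \eqref{err2},
\begin{align*}
\mathcal N_u(\sigma)&\le\int_\D|\sigma|_H^2\exp\big(\Psi_1+\hat q-\psi_u(0)\big)\,c\,dA\\
&\le\theta^{-1/4}\exp\big(\Psi_1(0)+\hat q(0)-\psi_u(0)\big)<\theta^{-1/4}\exp(2\varepsilon)=\theta^{-1/2}.
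\end{align*}

Now let $W$ be a Stein neighborhood of the graph. By Cartan's Theorem A, after shrinking $W$ we may assume that $E|_W$ is generated by finitely many holomorphic sections $e_1,\dots,e_l$. By Theorem B, the surjection $\mathcal O^l\to E|_W$ has a holomorphic right inverse. This inverse is bounded on the compact graph. Hence
\[
\sigma(z)=\sum_if_i(z)\,e_i(z,u(z)),
\]
where the $f_i$ are holomorphic on $\D$ and $|f_i|\le C|\sigma|_H$.

The function $\eta(u)^{-2}\exp(\psi_u)$ is positive and continuous on $\bar\D$, so $f_i\in L^2(c\,dA)$. The measure $c\,dA$ is radial, so the Taylor polynomials of $f_i$ converge to $f_i$ in this space. Take $S(z,x)=\sum_iT_i(z)e_i(z,x)$, where $T_i$ is a Taylor polynomial of $f_i$ of sufficiently high degree.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem \ref{bundle}]
For $u\in\mathcal K$ take $W$ and $S$ from Proposition \ref{section}, and choose an open set $W'\Subset W$ containing the graph of $u$. By the uniform continuity properties noted in the setup, there is $r>0$ such that every $y\in C(\bar\D,M)$ with $d_\infty(y,u)<r$ satisfies:
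\begin{enumerate}
\item[(i)] $y(\bar\D)\subset\Omega$, and the graph of $y$ lies in $W'$;
\item[(ii)] if $y\in\mathcal A$, then $\mathcal N_y\big(S(\cdot,y(\cdot))\big)<\theta^{-1/2}$.
\end{enumerate}
By Proposition \ref{compact}, finitely many of these balls cover $\mathcal K$. Denote their data by $u_j,r_j,W_j',W_j,S_j$, for $1\le j\le N$. Put
\[
d_j(y)=\max\{0,r_j-d_\infty(y,u_j)\},\qquad d_0=\min_{\mathcal K}\sum_{j=1}^Nd_j>0,\qquad
P_j=\frac{d_j}{\max\{d_0,\sum_{i=1}^Nd_i\}} .
\]
The functions $P_j\ge0$ are continuous on $C(\bar\D,M)$. They satisfy $\sum_jP_j\le1$ everywhere and $\sum_jP_j=1$ on $\mathcal K$.

Multiply $\phi(S_j)$ by a smooth cut-off function that has compact support in $W_j$ and equals $1$ on $W_j'$. This gives a $(1,0)$ vector field $X_j(z,\cdot)$ on $M$, depending on $z\in\C$. It is smooth and compactly supported in $\C\times M$, and it is holomorphic on $W_j'$.

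For $\alpha$ in the simplex $\Sigma=\{\alpha\in\mathbb R^N:\alpha_j\ge0,\ \sum_j\alpha_j\le1\}$, put $X_\alpha=\sum_j\alpha_jX_j$. For $z\in\bar\D$ let $\gamma_z:[0,1]\to M$ be the solution of the ordinary differential equation which, in holomorphic coordinates, reads
\begin{equation}\label{ray}
\frac{d\gamma_z}{dr}=z\,X_\alpha(rz,\gamma_z(r)),\qquad\gamma_z(0)=p .
\end{equation}
It exists because $X_\alpha$ has compact support. Define $y_\alpha(z)=\gamma_z(1)$. By uniqueness, $\gamma_z(r)=y_\alpha(rz)$. The map $\alpha\mapsto y_\alpha$ is continuous from $\Sigma$ to $C(\bar\D,M)$. By Brouwer's theorem there is $\alpha\in\Sigma$ such that $y=y_\alpha$ satisfies
\begin{equation}\label{fixed}
\alpha_j=P_j(y)\qquad(1\le j\le N).
\end{equation}

We have $\alpha\ne0$. Otherwise $y$ would be the constant map $p$, which lies in $\mathcal K$, and \eqref{fixed} would give $\sum_j\alpha_j=1$.

Whenever $\alpha_j>0$ we have $d_\infty(y,u_j)<r_j$. By (i), $y(\bar\D)\subset\Omega$ and $X_\alpha$ is holomorphic near the graph of $y$. The right-hand side of \eqref{ray} is therefore holomorphic in $(z,\gamma)$ near each trajectory. By holomorphic dependence on parameters, $y$ is holomorphic on $\D$, and so $y\in\mathcal A$. Evaluating \eqref{ray} at $r=1$ gives
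\[
y'=\phi(s),\qquad\text{where}\quad s(z)=\sum_{\alpha_j>0}\alpha_jS_j(z,y(z)).
\]
The functional $\mathcal N_y$ is convex and vanishes at $0$. By (ii), $\mathcal N_y(s)<\theta^{-1/2}$, so $y\in\mathcal S\subset\mathcal K$. Now \eqref{fixed} gives $\sum_j\alpha_j=1$, and hence $s(0)=e$. Since $\Omega\subset B(p,L)$, the pair $(y,s)$ has all the required properties.
\end{proof}

\section{Schwarz lemmas and comparison theorems}

In this section we deduce the remaining results of the introduction. Throughout we apply Theorem \ref{bundle} with $(E,H)=(T^{1,0}M,g)$ and $\phi=\mathrm{id}$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $v\ne0$ and let $r>0$ satisfy $\lambda r^2|v|_g^2<2$. Choose $\theta\in(0,1)$ with $\lambda r^2|v|_g^2\le2\theta$. Closed balls are compact because $g$ is complete. Theorem \ref{bundle} with $e=rv$ gives a holomorphic disc with $u'(0)=rv$. Hence $\K_M(v)\le1/r$, and \eqref{maineq} follows by taking the supremum over $r$.
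\end{proof}

\begin{proof}[Proof of Corollaries \ref{schwarz} and \ref{liouville}]
We have $\K_N(f_*v)\le\K_M(v)$, which gives the first assertion of Corollary \ref{schwarz}. The second follows from \eqref{ahlfors}, applied to $(N,h)$.

If $\lambda=0$, then $\K_M\equiv0$. The Kobayashi pseudodistance is the integrated form of $\K_M$ \cite{Roy71}, so it vanishes as well. Holomorphic maps do not increase it, and therefore every holomorphic map to a hyperbolic manifold is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Let $L_0$ be the constant of Theorem \ref{bundle} for $\theta=1/2$. Apply that theorem to the positive multiple $e$ of $v$ with $|e|_g=\min\{\lambda^{-1/2},r/L_0\}$.
\end{proof}

For Theorem \ref{GW} we need an elementary fact about K\"ahler curvature tensors.

\begin{lemma}\label{algebra}
If $g$ is K\"ahler and $-b\le\HSC(M,g)\le0$, then $\HBSC(M,g)\ge-b$.
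\end{lemma}

\begin{proof}
Put $Q(v)=-R^g(v,\bar v,v,\bar v)$, so that $0\le Q(v)\le b|v|^4$. Let $v,w$ be linearly independent unit vectors. After multiplying $w$ by a unit scalar, we may assume that $\langle v,w\rangle$ is real. Then
\[
v=\alpha e_1+\beta e_2,\qquad w=\alpha e_1-\beta e_2,
\]
where $e_1,e_2$ are orthonormal and $\alpha,\beta$ are real with $\alpha^2+\beta^2=1$. Put $T=\operatorname{Re}R^g(e_1,\bar e_2,e_1,\bar e_2)$. The K\"ahler symmetries give
\begin{align*}
-R^g(v,\bar v,w,\bar w)&=\alpha^4Q(e_1)+\beta^4Q(e_2)+2\alpha^2\beta^2T,\\
8T&=Q(e_1+ie_2)+Q(e_1-ie_2)-Q(e_1+e_2)-Q(e_1-e_2).
\end{align*}
The second identity shows that $T\le b$. The first then gives $-R^g(v,\bar v,w,\bar w)\le b(\alpha^2+\beta^2)^2=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GW}]
The lower bound in \eqref{GWeq} is \eqref{ahlfors}. The upper bound is Theorem \ref{main}, combined with Lemma \ref{algebra} in the K\"ahler case.
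\end{proof}

Finally, applying Corollary \ref{schwarz} to the identity map gives a comparison theorem of the kind proved in \cite{XYY24} for compact manifolds.

\begin{cor}
Let $g$ and $h$ be Hermitian metrics on $M$, with $g$ complete. Suppose that $\HBSC(M,g)\ge-\lambda$ and $\HSC(M,h)\le-\lambda$ for some $\lambda>0$. Then
\[
|v|_h^2\le\frac2\lambda\K_M(v)^2\le|v|_g^2 .
\]
In particular, $d_h\le d_g$ and $\mathrm{Vol}(U,h)\le\mathrm{Vol}(U,g)$ for every open set $U\subset M$.
\end{cor}

\end{document}
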